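\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{itemsep=1pt,topsep=2pt,label=(\arabic*)}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}\newcommand{\bT}{\mathbb T}
\newcommand{\bB}{\mathbb B}\newcommand{\Be}{\mathbb B_e}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\Bp}{\mathbb B_{\mathrm{dR}}^+}
\newcommand{\mX}{\mathcal X}\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}\newcommand{\mR}{\mathcal R}
\newcommand{\mP}{\mathcal P}\newcommand{\mO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\ed}{ed}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
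\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\large\textbf{Incompressibility at Bounded Level for Congruence
Covers of Mixed Shimura Varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute the essential $p$-dimension of the steps in the congruence tower
of an arbitrary mixed Shimura variety $X$. For every prime $p\ge5$, and
whatever lattice defines the levels, each cover $X(p^{n+1})\to X(p^n)$ with
$n\ge1$ has essential $p$-dimension $\dim X$. Thus level $p^2$ is always
$p$-incompressible; levels $27$ and $64$ serve for $p=3$ and $p=2$. The
exponent $2$ is optimal, but level $p$ suffices once $p$ exceeds six times
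the rank of the lattice. Nothing is assumed about the boundary, the type of
the datum, or the structure of the group at $p$. This raises Chen's lower
bound $\dim U_1$ to the largest possible value.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a field containing $\C$ and $\mathcal A$ a finite \'etale
$F$-algebra. The \emph{essential dimension} $\ed(\mathcal A/F)$ is the least
transcendence degree over $\C$ of a subfield of $F$ over which $\mathcal A$
is defined. For a prime $p$, the \emph{essential $p$-dimension}
$\ed(\mathcal A/F;p)$ is the least value of $\ed(\mathcal A\otimes_FF'/F')$
for $F'/F$ finite of degree prime to $p$. These invariants are due to
Buhler--Reichstein \cite{BR} and Reichstein--Youssin \cite{RY}. For a finite
\'etale cover $X'\to X$ of an irreducible variety one applies them to the
generic fiber, and calls the cover \emph{$p$-incompressible} if
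$\ed(X'\to X;p)=\dim X$.

Let $(P,\mX)$ be a mixed Shimura datum in the sense of Pink \cite{Pink}. We
write $W$ for the unipotent radical of $P$ and $U\subset W$ for its part of
weight $-2$. Fix a connected component $\mX^0\subset\mX$. A neat open compact
subgroup $K_f\subset P(\Af)$ and an element $p_f\in P(\Af)$ determine a group
$\Gamma=\Stab_{P(\Q)}(\mX^0)\cap p_fK_fp_f^{-1}$ and a smooth quasi-projective
variety $\Gamma\backslash\mX^0$. An open subgroup $K_f'\unlhd K_f$ gives a
\emph{congruence cover} $\Gamma'\backslash\mX^0\to\Gamma\backslash\mX^0$.

Farb, Kisin and Wolfson \cite{FKW1} proved $p$-incompressibility of the level
$p$ cover for many pure Shimura varieties of classical type, using
Serre--Tate theory at a prime of good ordinary reduction. Fakhruddin and
Saini \cite{FaS} reached some non-ordinary cases. Brosnan and Fakhruddin
\cite{BF} obtained lower bounds from fixed points on toroidal
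compactifications, and conjectured that all sufficiently high levels $p^n$ are
$p$-incompressible. In \cite{FKW2}, prismatic cohomology near the boundary
settles level $p$ for irreducible domains when the rational and real ranks
agree and $p$ is large.

The mixed case was taken up by Chen \cite[Theorem 1.1]{Chen}. For every
rational boundary component, with weight $-2$ group $U_1$, Chen bounds the
essential $p$-dimension from below by the $p$-rank of a quotient of two
lattices in $U_1(\Q)$, and shows that a suitable $K_f'$ makes this bound equal
to $\dim U_1$. This is sharp for the universal families over Siegel modular
varieties. In general $\dim U_1$ is much smaller than $\dim\mX^0$.

Consider for instance the universal abelian surface over a compact Shimura
curve. This is a projective threefold, and $U_1$ is trivial. We will see that
its cover of level $p^2$ has essential $p$-dimension $3$ for all $p\ge5$, and
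that its cover of level $p$ does for all $p\ge19$. The primes dividing the
discriminant of the quaternion algebra are included.

We now state the main theorem. Put $d=\dim\mX^0$ and $P'=P^{\mathrm{der}}$,
and fix a prime $p$. Choose a faithful representation $V$ of $P'_{\Q_p}$, any
$\Z_p$-lattice $L\subset V$, and a neat open compact subgroup
$K^p\subset P'(\Af^p)$. For $n\ge0$ define
\begin{align*}
K(p^n)&=\{g\in P'(\Q_p)\mid gL=L,\ (g-1)L\subset p^nL\},\\
\Gamma(p^n)&=\Stab_{P'(\Q)}(\mX^0)\cap K^pK(p^n),\qquad
X(p^n)=\Gamma(p^n)\backslash\mX^0 .
\end{align*}
Take the Lie algebra of a maximal unipotent subgroup of $P'$ over
$\overline\Q_p$, and let $m$ be the least integer such that every product of
$m$ of its elements vanishes on $V$. Thus $m\le\dim V$. Finally put
\[
(q,n_p)=(p,1)\ \text{ for }p\ge5,\qquad (q,n_3)=(3,2),\qquad (q,n_2)=(4,4).
\]

\begin{theorem}\label{main}
Let $(P,\mX)$ be any mixed Shimura datum and $p$ any prime.
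\begin{enumerate}
\item For every $n\ge n_p$,
\[
\ed\bigl(X(qp^n)\to X(p^n);p\bigr)=d .
\]
There is even a homomorphism $\Gamma(p^n)/\Gamma(qp^n)\to(\Z/q)^d$ whose
associated torsor over $X(p^n)$ is $p$-incompressible. The cover
$X(qp^n)\to X(1)$ is $p$-incompressible as well.
\item If $p>6m$, then $X(p)\to X(1)$ is $p$-incompressible.
\item For every neat $K_f\subset P(\Af)$ and every $p_f$ there is an open
subgroup $K_f'\unlhd K_f$, defined by a condition at $p$, such that
$\ed(\Gamma'\backslash\mX^0\to\Gamma\backslash\mX^0;p)=d$.
\item There is a choice of $(V,L)$ for which $X(p)=X(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) is \cite[Theorem 1.1(4)]{Chen} with $d$ in place of $\dim U_1$.
Parts (1) and (2) say that the necessary depth does not depend on the datum.
The variety may be compact or not of abelian type, and $P_{\Q_p}$ may be
wildly ramified or anisotropic.
\end{remark}

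\begin{remark}
By (4), the range $n\ge1$ in (1) is optimal for every $p\ge5$ and every datum
with $d>0$. The condition in (2) is optimal up to the constant $6$, since
the conclusion can fail for $p=m-1$. We do not settle the step $n=1$ at $p=3$,
the values $n\le3$ at $p=2$, or the single steps $X(2^{n+1})\to X(2^n)$.
Chen's inequality applies to arbitrary pairs $K_f'\unlhd K_f$, and some
earlier results reach level $p$ for small $p$. These statements are not
consequences of Theorem \ref{main}.
\end{remark}

\begin{remark}
In place of a neighborhood of a cusp, we map a $p$-adic torus of explicit
size into $X(p^n)$ and compute the monodromy on it. The idea that wild
ramification can stand in for fixed points comes from \cite{FKW1}. Our
criterion rests on the classical estimate for the radius of convergence of a
$p$-adic differential equation, which Baldassarri \cite{Bal} applied to covers
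of curves. The local constructions adapt Cartan's factorization lemma,
Dwork's Frobenius trick, and arguments on $\varphi$-modules of the kind found
in \cite{KL}. The use of subvarieties of type $A$ to study general Shimura
varieties goes back to Piatetski-Shapiro, Borovoi and Milne; see \cite{DLLZ}.
\end{remark}

Section \ref{sec:ed} proves the criterion for $p$-incompressibility, and
Section \ref{sec:per} collects the facts we need on period rings. Section
\ref{sec:sh} shows that a period matrix written down locally always comes from
a map to the Shimura variety. In Section \ref{sec:proof} we construct two such
matrices and prove Theorem \ref{main}(1)--(3). Section \ref{sec:ex} gives
examples, and Section \ref{sec:sharp} proves part (4).

\section{Essential dimension}\label{sec:ed}

Put $C=\C_p$ and $\omega=|p|^{1/(p-1)}$. In this section essential dimension
is taken over $C$. Let $\mK$ be the completion of $C(z_1,\dots,z_d)$ for the
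Gauss norm. A \emph{unit derivation} is a derivation
$\partial=\sum a_i\,\partial/\partial z_i$ of $\overline\mK$ with
$a_i\in\overline\mK$ and $\max|a_i|=1$.

\begin{definition}
A finite extension $\mL\subset\overline\mK$ of $\mK$ is \emph{wild in all
directions} if no unit derivation satisfies
\begin{equation}\label{eq:tame}
|\partial y|\le\omega^{-1}|y|\qquad\text{for all }y\in\mL .
\end{equation}
\end{definition}

\begin{theorem}\label{crit}
Let $X'\to X$ be a finite \'etale cover of an irreducible $C$-variety of
dimension $d$. Suppose that the fiber over some $\mK$-point of $X$ has a
residue field containing a field $\mL$ that is wild in all directions. Then
the cover is $p$-incompressible.
\end{theorem}

\begin{proof}
Suppose not. Then the fiber has essential $p$-dimension less than $d$. This
is clear if the $\mK$-point is not generic. Otherwise it holds because, for
$F'/C(X)$ of degree prime to $p$, some factor of $F'\otimes\mK$ has degree
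prime to $p$. Inside $\overline\mK$ we therefore have an extension $\mK'/\mK$
of degree prime to $p$, a field $C\subset F_0\subset\mK'$ of transcendence
degree less than $d$, and a finite extension $F_1/F_0$, such that $\mL$ lies
in $\mL'=\mK'F_1$.

Killing a transcendence basis of $F_0$ imposes fewer than $d$ linear
conditions on $(a_i)$. So some unit derivation $\partial$ with $a_i\in\mK'$
kills $F_0$, and hence $F_1$. The value group of $\mK$ is divisible and
$p\nmid[\mK':\mK]$, so $\mK'/\mK$ is unramified by Ostrowski's defect formula.
Hence $|\partial y|\le|y|$ on $\mK'$.

Each $y\in\mL'$ is a finite sum of products of elements of $\mK'$ and $F_1$,
so the sequence $\partial^jy$ is bounded. For $x\in C$ with $|x|<\omega$, the
series $\epsilon_x(y)=\sum_j\partial^j(y)x^j/j!$ therefore converges and
defines a $C$-algebra endomorphism of $\mL'$. It preserves $\mO_{\mK'}$, and
so also the integral closure $\mO_{\mL'}$. Since $|\mL'|=|C|$, we get
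$|\epsilon_x(y)|\le|y|$. Cauchy's inequality for the coefficient of $x$ now
gives \eqref{eq:tame}, a contradiction.
\end{proof}

\begin{lemma}\label{kummer}
Let $c\in C$ satisfy $\omega^p\le|c|<\omega$ and $|c|^{1-1/q}>|q|/\omega$.
Then the field generated over $\mK$ by $q$-th roots $y_i$ of the elements
$\exp(c(z_i-1))$, $1\le i\le d$, is wild in all directions.
\end{lemma}

\begin{proof}
If $|y^p-1|\le r$ with $\omega^p\le r<1$, then $|y-1|\le r^{1/p}$. Hence
$|y_i-1|\le|c|^{1/q}$. If $|a_i|=1$, then
$|\partial(y_i-1)|=|c/q|>\omega^{-1}|c|^{1/q}$.
\end{proof}

\section{The period matrix method}\label{sec:per}

\subsection{Period rings}

Let $k\subset C$ be a finite extension of $\Q_p$, which we enlarge freely. Put
$R=k\langle z_1^{\pm1},\dots,z_d^{\pm1}\rangle$ and $\bT=\operatorname{Sp}R$,
with base point $b=(1,\dots,1)$. Let $A$ be the completed ring of functions on
the universal pro-finite-\'etale cover of $\bT$, with its spectral norm. It is
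a connected perfectoid $C$-algebra with an action of $\Pi=\pi_1(\bT_C,b)$, and
all finite \'etale covers of $A$ and of $A^\flat$ split. Fix a point $A\to C$
over $b$, again written $b$. Fix also a map $A\to\widehat{\overline\mK}$ over
the Gauss point; it induces a homomorphism $\Gal(\overline\mK/\mK)\to\Pi$.

For $s>0$, the ring $\mathrm W(A^{\flat\circ})[1/p[p^\flat]]$ carries the norm
\[
\Bigl\|\sum p^i[a_i]\Bigr\|_s=\sup_i|p|^i|a_i|^s ,
\]
and $\|\varphi f\|_s=\|f\|_{ps}$. Write $\|\cdot\|=\|\cdot\|_1$. Let $\bB$ be
the completion for all of these norms and $\mR^+$ the completion for
$\|\cdot\|$. With $t=\log[\epsilon]$ as usual, put
\[
\Be=\bB[1/t]^{\varphi=1},\qquad \mR=\mR^+[1/t].
\]
The following facts are standard; see \cite{FF}, \cite{KL} and
\cite[Chapter II]{FSc}. The map $\theta\colon\mR^+\to A$ does not increase
norms and has kernel $t\mR^+$. The ring $\mR^+$ embeds in its $t$-adic
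completion $\Bp$. One has $\|tf\|=\omega^p\|f\|$, so the norm extends to $\mR$.
Finally $\Be\subset\mR\subset\bB_\dR$, and
\begin{equation}\label{eq:fund}
\Be\cap\Bp=\Q_p .
\end{equation}
We write $A_{\inf}$ and $B_\dR^+$ for the usual rings attached to $C$. The
norm of a matrix is the largest norm of an entry.

\begin{lemma}\label{add}
\begin{enumerate}
\item If $w\in A$, $|w|<\omega$, and $x\in A^\flat$ has $x^\sharp=\exp w$, then
$\|\log[x]\|\le\max(|w|,\omega^p)$.
\item Every $f\in\mR$ is a sum $e+r$ with $e\in\Be$, $r\in\mR^+$ and
$\|e\|,\|r\|\le\|f\|$.
\item $\Be$ is closed in $\mR$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\rho=\max(|w|,\omega^p)$. Each $p^j$-th root of $\exp w$ is within
$\rho^{1/p^j}$ of $1$, so $|x-1|\le\rho$. The $i$-th Teichm\"uller coefficient
of $[x]-1$ is divisible by $(x-1)^{1/p^i}$, and $|p|^i\rho^{1/p^i}\le\rho$.
Thus $\|[x]-1\|\le\rho<\omega$, and the logarithm obeys the same bound.

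(2) Units of $A$ have $p$-th roots. Scaling by a power of $p$ and using (1),
we can lift any $w\in A$ to some $\ell(w)\in\bB^{\varphi=p}$ with
$\|\ell(w)\|\le|w|$. If $f=a/t^j$ with $a\in\mR^+$ and $j\ge1$, then
$\ell(\theta a)\ell(1)^{j-1}/t^j\in\Be$ has norm at most $\|f\|$. Subtracting
it lowers $j$, and we conclude by induction.

(3) By (2) it suffices to treat a limit $r\in\mR^+$ of elements $e_i\in\Be$.
Write $e_i-r=e_i'+r_i'$ as in (2). Then $r+r_i'\in\Q_p$ by \eqref{eq:fund},
and $r_i'\to0$. So $r\in\Q_p$.
\end{proof}

\begin{lemma}\label{factor}
Let $g=1+e+r+f$ be an invertible matrix over $\mR$, where $e$ has entries in
$\Be$ and $r$ in $\mR^+$. Suppose that $\|e\|,\|r\|\le\delta$ and
$\|f\|\le\eta$, with $\delta^2\le\eta<1$. Then $g=\Psi\Theta$ with $\Psi$
invertible over $\Be$, $\Theta$ invertible over $\mR^+$, and
$\|\Psi-1-e\|\le\eta$.
\end{lemma}

\begin{proof}
The matrix $g_1=(1-e)g(1-r)$ satisfies $\|g_1-1\|\le\eta$. Inductively write
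$g_i-1=e_i+r_i$ by Lemma \ref{add}(2), and put $g_{i+1}=(1-e_i)g_i(1-r_i)$. Then
$\|g_{i+1}-1\|\le\|g_i-1\|^2$. So the product $\Theta^{-1}=(1-r)(1-r_1)\cdots$
converges to an invertible matrix over $\mR^+$, and $\Psi=g\Theta^{-1}$ is the
inverse of $\lim_i(1-e_i)\cdots(1-e_1)(1-e)$. This gives the estimate. The
entries of $\Psi^{\pm1}$ lie in $\mR$ and in the closure of $\Be$, hence in
$\Be$.
\end{proof}

\subsection{The period matrix of a local system}

Let $\mathbb V$ be a de Rham $\Q_p$-local system on $\bT$ that contains a
lattice. Let $V_b$ be its stalk and $\varrho\colon\Pi\to GL(V_b)$ its geometric
monodromy. Suppose the connection on $D_\dR(\mathbb V)$ is trivial. The
horizontal part of the comparison isomorphism \cite[\S\S7--8]{Sch} maps
$V_b\otimes\bB_\dR$ onto $D_\dR(V_b)\otimes_k\bB_\dR$. Composing with the
inverse of the comparison isomorphism at $b$, we get
$\Psi\in GL(V_b\otimes\bB_\dR)$ such that $\Psi(b)=1$,
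$\sigma(\Psi)=\Psi\varrho(\sigma)$ for $\sigma\in\Pi$, and
\begin{equation}\label{eq:lattice}
\Psi(V_b\otimes\Bp)=\Fil^0\bigl(D_\dR(\mathbb V)\otimes\mO\bB_\dR\bigr)^{\nabla=0}.
\end{equation}

\begin{proposition}\label{shimizu}
The entries of $\Psi^{\pm1}$ lie in $\Be$.
\end{proposition}

\begin{proof}
Shimizu \cite[\S7]{Sh} proves that such a $\mathbb V$ is horizontal semistable
after a finite extension of $k$. This means that the horizontal comparison
isomorphism comes from an isomorphism
$V_b\otimes\bB_{\mathrm{st}}\cong D_{\mathrm{st}}\otimes\bB_{\mathrm{st}}$
that respects Frobenius and monodromy, where $D_{\mathrm{st}}$ is a constant
$(\varphi,N)$-module. The same then holds for its value at $b$. So the entries
lie in $\bB_{\mathrm{st}}^{\varphi=1,N=0}=\bB_{\max}^{\varphi=1}$. This ring
maps into $\Be$, because a Frobenius eigenfunction defined for $s\ge1$ extends
to all $s$.
\end{proof}

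\section{Mixed Shimura varieties at $p$}\label{sec:sh}

\subsection{Mixed Shimura data}

Write $P=W\rtimes G$ with $G$ reductive, so that
$P'=W\rtimes G^{\mathrm{der}}$. By \cite[2.17]{Pink}, some point $h$ of $\mX^0$
factors through $G_\R$, and we may take it to factor through a maximal
$\Q$-torus. Let $\bar T$ and $\bar h$ be the images of this torus and of $h$
in $P/Z(P)$. The group $P'\rtimes\bar T$, with the conjugacy class of
$(1,\bar h)$, is a mixed Shimura datum with derived group $P'$. Like $P$, it is
a central extension of $P/Z(P)$, so it has the same $\mX^0$ and the same
varieties $X(p^n)$. By \cite[1.19]{Pink} it satisfies:
\begin{itemize}
\item[(Z)] the torus $P/P'$ is an almost direct product of a $\Q$-split torus
and a torus of compact type.
\end{itemize}
Until Subsection \ref{sub:end} we therefore assume (Z), and that $\mX$ is a
conjugacy class of homomorphisms. Neat arithmetic subgroups of $P(\Q)$ then lie
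in $P'(\Q)$ and act freely on $\mX$. Fix a neat open compact subgroup
$J^p\subset P(\Af^p)$ with $J^p\cap P'(\Af^p)\subset K^p$.

\subsection{A special point adapted to $p$}

\begin{lemma}\label{special}
There are a maximal $\Q$-torus $T\subset G$, a point $h\in\mX^0$ factoring
through $T_\R$, a connected reductive $\Q$-group $H$ with
$T\subset H\subset G$, and an isomorphism $\iota\colon\C\to C$, with the
following properties.
\begin{enumerate}
\item All simple factors of $H^{\mathrm{ad}}$ are of type $A$, and $H_{\Q_p}$ is
a Levi subgroup of a parabolic subgroup $Q\subset G_{\Q_p}$.
\item There is a Borel subgroup $B$ with $T\subset B\subset Q$, defined over a
finite unramified extension $k_0/\Q_p$, that contains the roots of Hodge type
$(-1,1)$ for $h$, transported by $\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\subset\C$ be an imaginary quadratic field in which $p$ splits, and
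$Q_0$ a minimal parabolic subgroup of $G_E$. Start with $h\in\mX^0$ factoring
through a maximal torus $T_\infty\subset G_\R$. Choose a Borel subgroup
$B_\infty\supset T_{\infty,\C}$ containing the roots of type $(-1,1)$, and let
$Q_\infty\supset B_\infty$ be conjugate to $Q_{0,\C}$. Complex conjugation
negates the roots of $T_\infty$, so it takes $Q_\infty$ to an opposite
parabolic. Hence the $G(\R)^0$-orbit of $Q_\infty$ is open in $(G_E/Q_0)(\C)$.
The $E$-points of the big cell are dense in this space. After conjugating by
$G(\R)^0$, we may thus assume that $Q_\infty$ comes from a parabolic $Q$ over
$E$.

Let $\bar Q$ be its conjugate under $\Gal(E/\Q)$. Then $H=Q\cap\bar Q$ is
defined over $\Q$, contains $T_\infty$ over $\R$, and is a Levi subgroup of $Q$
over $E$. As $Q$ is minimal, $H_E^{\mathrm{ad}}$ is anisotropic. An anisotropic
simple group over a totally imaginary number field is of type $A$
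\cite[Theorem 6.25]{PR}. Since $\iota(E)\subset\Q_p$ for every $\iota$, this
gives (1).

The group $H_{\Q_p}$ is quasi-split over $\Q_p^{\mathrm{ur}}$, and it has a
maximal $\Q_p^{\mathrm{ur}}$-split torus defined over $\Q_p$
\cite[5.1.12]{BT}. The centralizer $T_p$ of that torus is a maximal torus lying
in a Borel subgroup over $\Q_p^{\mathrm{ur}}$. The variety of pairs $(y,B')$,
with $y\in\Lie H$ regular semisimple and $B'\subset H$ a Borel subgroup with
$y\in\Lie B'$, is geometrically irreducible. Apply Hilbert irreducibility with
weak approximation \cite[\S\S3.3--3.5]{Se} to its base change to $E$. We obtain
$y\in\Lie H$ whose centralizer $T$ is $H(\Q_p)$-conjugate to $T_p$ and
$H(\R)^0$-conjugate to $T_\infty$, and for which $\Gal(\overline\Q/E)$ permutes
transitively the Borel subgroups of $H$ containing $T$.

Conjugating $h$ and $B_\infty$ by $H(\R)^0$, assume $T_\infty=T_\R$. By
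transitivity there is an embedding $\overline\Q\to\overline\Q_p$ under which
$B_\infty\cap H$ is defined over an unramified field. Extend it to $\iota$, and
let $B$ be the image of $B_\infty$.
\end{proof}

We identify $\C$ with $C$ by $\iota$; this does not change essential dimension.
Assume that $k$ contains $k_0$ and splits $T$. Put
\[
N=W\rtimes R_uQ,\qquad \fu=\Lie(W\rtimes R_uB).
\]
These are defined over $\Q_p$ and $k_0$ respectively. Let
$\fn\subset\Lie P_k$ be the sum of the Hodge components of type $(-1,*)$. It
has dimension $d$. We have $\fu_k=\fn\oplus\fu^0$, where $\fu^0$ has type
$(0,*)$, and $\fn$ is an abelian ideal of $\fu_k$.

We also need a contracting element. Combining a cocharacter that defines $Q$
with a large multiple of the weight gives a $\Q_p$-cocharacter $\lambda$ of
$Z(H)^0$ with positive weights on $\Lie N$. Class groups of tori are finite. So
a power of $\lambda(p)$ differs from a rational point by an element of any
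prescribed open compact subgroup of $Z(H)^0(\Af)$. This gives
\[
\tau\in Z(H)^0(\Q)\cap J^p
\]
whose eigenvalues on $\Lie N$ have $p$-adic absolute value less than $1$. It
fixes $h$, and so it preserves $\mX^0$.

\subsection{The period map}

This subsection applies, functorially, to any datum that satisfies (Z) and has
a chosen special point $(T,h)$. Let $J=J^pJ_p\subset P(\Af)$ be open and
compact, and $\Gamma_J=\Stab_{P(\Q)}(\mX^0)\cap J$. Using the canonical model
\cite[Chapter 11]{Pink}, view $S=\Gamma_J\backslash\mX^0$ as a rigid space over
$k$, with the point $x_0$ given by $h$. The tower at $p$ attaches a local system
on $S$ to each representation of $P_{\Q_p}$. Its geometric monodromy is the
inclusion $\Gamma_J\subset P(\Q_p)$.

At $x_0$ the Galois group acts through $T(\Q_p)$ by the reciprocity law. This
action is de Rham, and the Hodge cocharacter of $h$ splits its Hodge filtration
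\cite[\S4]{LZ}. A local system on a smooth connected rigid space that is de Rham
at one classical point is de Rham \cite[Theorem 3.9]{LZ}. So all our local
systems are de Rham.

Let $D$ be the fiber functor $D_\dR$ at $x_0$, and
$P_\dR=\mathrm{Aut}^\otimes(D)$. The spaces $\fn$ and $\fu^0$ are sums of weight
spaces of $T$. They therefore correspond to subspaces
$\fn_\dR,\fu^0_\dR\subset\Lie P_\dR$, and the comparison isomorphism at $x_0$
gives
\begin{equation}\label{eq:twist}
\fn_\dR\otimes_kB_\dR^+=t^{-1}\fn\otimes_kB_\dR^+,\qquad
\fu^0_\dR\otimes_kB_\dR^+=\fu^0\otimes_kB_\dR^+ .
\end{equation}
Let $\mP=\mathrm{Isom}^\otimes(D\otimes\mO_S,D_\dR)$. This is a $P_\dR$-torsor
on $S$ with a flat connection and a base point over $x_0$. The Hodge filtration
defines a map $\gamma\colon\mP\to P_\dR/\Fil^0P_\dR$. We identify $\fn_\dR$
with an open cell of the target by the exponential map.

\begin{proposition}\label{KS}
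The map $\gamma$ is \'etale on each horizontal leaf. Equivalently, the
Kodaira--Spencer map $T_S\to D_\dR(\Lie P)/\Fil^0$ is an isomorphism.
\end{proposition}

\begin{proof}
For pure data this is \cite[Corollary 1.6]{DLLZ}. In general both sides have
rank $d$. By functoriality for $P\to P/U\to P/W$, it suffices to prove
injectivity along the fibers of the two induced maps of Shimura varieties.

Such a fiber $F$ is a torus or an abelian variety \cite[Chapter 3]{Pink}. Take
any classical point as its origin. Its topological fundamental group is a
lattice in $U(\Q)$ or $(W/U)(\Q)$. So on $F$ the monodromy factors through
$V_pF\rtimes\Gal(\bar k/k)$ and is injective on $V_pF$. Since $D_\dR$ is strict
for the filtrations, we are reduced to the Kummer local system, the extension
of $\Q_p$ by $V_pF$ defined by the torsor $\varprojlim_pF\to F$.

This torsor is additive, so its Kodaira--Spencer map is translation invariant.
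Suppose it has a kernel. Then the Hodge filtration is horizontal along a small
analytic one-parameter subgroup of $F$. Inside it choose a one-dimensional
rigid torus $\bT$, based at the origin, on which the connection is trivial. By
\eqref{eq:lattice}, Proposition \ref{shimizu} and \eqref{eq:fund}, the matrix
$\Psi$ is constant, so the geometric monodromy on $\bT$ is trivial. All points
of $\bT(k)$ then have the same Kummer class as the origin. They therefore lie
in the finite group $\bigcap_jp^jF(k)$, which is absurd.
\end{proof}

\subsection{Charts}

Let $Z\in\fn_\dR\otimes_kR$ with $Z(b)=0$. Let $\tilde Z\in\fn_\dR\otimes_k\Bp$
be a lift of $Z$ under $\theta$. By \eqref{eq:twist}, the coset
$\exp(\tilde Z)P'(\Bp)$ does not depend on the lift. In particular it is stable
under $\Pi$.

\begin{definition}
A \emph{chart with period $Z$} is a map $u\colon\bT\to S$ with a horizontal lift
$\tilde u\colon\bT\to\mP$ that preserves base points and satisfies
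$\gamma\circ\tilde u=Z$. A \emph{period matrix for $Z$} is an element
\[
\Psi\in GL(V\otimes\Be)\cap\exp(\tilde Z)\,GL(V\otimes\Bp).
\]
It is \emph{normalized} if $\Psi(b)=1$. Its \emph{monodromy} is
$\varrho(\sigma)=\Psi^{-1}\sigma(\Psi)$, $\sigma\in\Pi$.
\end{definition}

By Proposition \ref{KS}, the germ of $\tilde u$ at $b$ always exists and is
determined by $Z$. Hence a chart is unique, and one that exists over $C$ is
defined over $k$.

By \eqref{eq:fund}, the matrices $\Psi(b)$ and $\varrho(\sigma)$ lie in $GL(V)$,
and $\Psi\Psi(b)^{-1}$ is the only normalized period matrix for $Z$. A
normalized $\Psi$ lies in $(NH^{\mathrm{der}})(\Be)$. Indeed, this group has no
characters, so it is the stabilizer of a vector $v$ in a representation of
$GL(V)$, and it contains $\exp\tilde Z$. Thus $\Psi^{-1}v$ has coordinates in
$\Be\cap\Bp$, and evaluating at $b$ gives $\Psi^{-1}v=v$. Consequently $\Psi$
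is a period matrix in every faithful representation of $P'$, and $\varrho$ takes
values in $P'(\Q_p)$.

\begin{theorem}\label{realize}
Suppose $Z$ has a normalized period matrix $\Psi$ whose monodromy $\varrho$
takes values in $K(p^n)$. Then there is an analytic map $\bT_C\to X(p^n)$ along
which the tower $(X(p^j))_{j\ge n}$ has monodromy $\varrho$.
\end{theorem}

\begin{proof}
Write $Z=Z_H+Z_N$ according to $\fn=(\fn\cap\Lie H)\oplus(\fn\cap\Lie N)$. Let
$\bar H$ be the product of the $\Q$-simple factors of $H^{\mathrm{ad}}$ on which
$h$ is nontrivial, and $\tilde H$ its simply connected cover. Steps 1--3 produce
a chart with period $Z_H$, for a suitable $J_p$. If $\bar H=1$ the constant map
will do.

\smallskip\noindent\emph{Step 1: lifting to $\tilde H$.}
Glue two trivial $\tilde H$-bundles by $\exp\tilde Z_H$ to get a bundle on the
Fargues--Fontaine curve of $A^\flat$. Its trivializations are the elements of
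$\tilde H(\Be)\cap\exp(\tilde Z_H)\tilde H(\Bp)$. The image $\bar\Psi$ of $\Psi$
under $NH^{\mathrm{der}}\to\bar H$ trivializes the induced $\bar H$-bundle. So
our bundle is basic at every geometric point, and hence trivial there because
$\tilde H$ is simply connected. Its trivializations then form a pro-\'etale
$\tilde H(\Q_p)$-torsor; see \cite[Theorems III.2.2, III.2.4]{FSc} for these two
facts.

The map $\tilde H(\Q_p)\to\bar H(\Q_p)$ has finite kernel and open image. So the
trivializations that induce $\bar\Psi$ form a finite \'etale cover of an open
and closed subset of $\operatorname{Spa}A$ containing $b$. Since $A$ is
connected and simply connected, $\bar\Psi$ has a lift $\tilde\Psi$ with
$\tilde\Psi(b)=1$. The monodromy of $\tilde\Psi$ lifts that of $\bar\Psi$, so it
lies in a compact subgroup of $\tilde H(\Q_p)$.

\smallskip\noindent\emph{Step 2: a chart of Hodge type.}
As $\bar H$ is of type $A$, there is a datum $(H_1,h_1)$ of Hodge type with
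derived group $\tilde H$, such that $h_1$ and $h$ have the same image in
$\bar H$ \cite[1.3.9, 2.3.10]{De}. In its symplectic representation choose a
$\Z_p$-lattice $L_1$ stable under the monodromy of $\tilde\Psi$. By Zarhin's
trick we may assume $L_1$ self-dual. Let $J_{1,p}\subset H_1(\Q_p)$ be its
stabilizer. Choose $J_p$, and a small $J_1^p$, so that
$\tilde J=\tilde H(\Af)\cap J_1^pJ_{1,p}$ maps into $J$. By
\cite[Lemma 2.1.2]{Ki}, the resulting variety $S_1$ is closed in a Siegel
modular variety $S_0$ of neat level prime to $p$. The corresponding torsor
$\mP_1$ is closed in $\mP_0$.

The base point of $S_0$ is a CM abelian variety, which we may assume has good
reduction. Let $\mathcal M$ be the generic fiber of the Rapoport--Zink space of
its polarized $p$-divisible group. There is a uniformization map
$\mathcal M\to S_0$ compatible with Tate modules \cite[Theorem 6.21]{RZ}. On
$\mathcal M$ the connection is trivial, and the period map is the
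Grothendieck--Messing map. Moreover, $\mathcal M$ parametrizes pairs consisting
of an admissible filtration and a lattice, self-dual up to a scalar, in the
sections of the corresponding modified bundle
\cite[\S24.1, Corollary 24.3.5]{SW}.

The pair $(Z_H,\tilde\Psi L_1)$ is a $\Pi$-invariant $A$-point of $\mathcal M$.
It gives a map $\bT_C\to\mathcal M\to S_0$, which is a chart with period $Z_H$.
By uniqueness of germs, its horizontal lift lands in $\mP_1$ near $b$. Since
$\mP_1$ is closed and $\bT$ is irreducible, it lands in $\mP_1$ everywhere. So
we have a chart of $S_1$.

\smallskip\noindent\emph{Step 3: passing to $S$.}
Let $T_2\subset T\times H_1$ be the Mumford--Tate torus of $(h,h_1)$. Its two
actions on $\tilde H$ agree, so $H_2=\tilde H\rtimes T_2$ is a Shimura datum
satisfying (Z) that maps to both $H_1$ and $P$. Take as its level the product of
$\tilde J$ and a small subgroup of $T_2(\Af)$. Then $S_2\to S_1$ is an
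isomorphism, because both arithmetic groups equal $\tilde H(\Q)\cap\tilde J$.
The map $H_2\to H_1\times T_2$ is a closed immersion, and the induced
$T_2$-torsor on $S_2$ is constant. So $\mP_2$ is closed in
$\mP_1\times T_{2,\dR}$, and the germ argument of Step 2 gives a chart of $S_2$.
Its image in $S$ is a chart $u_0$ with period $Z_H$.

\smallskip\noindent\emph{Step 4: perturbation.}
By Proposition \ref{KS}, the coordinate vector fields of $\fn_\dR$ lift to
commuting horizontal vector fields $\partial_i$ on $\gamma^{-1}(\fn_\dR)$. They
are bounded operators on each of finitely many affinoids covering
$\tilde u_0(\bT)$. So the flow $\exp(\sum w_i\partial_i)$ converges there for all
small $w$. Applying it to $\tilde u_0$ with $w=Z'-Z_H$ gives a chart with period
$Z'$, for every $Z'$ near $Z_H$ with $Z'(b)=0$. Now $\Ad(\tau^j)Z\to Z_H$ as
$j\to\infty$. Replacing $\tau$ by a power, we get a chart $u$ with period
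$Z'=\Ad(\tau)Z$.

\smallskip\noindent\emph{Step 5: monodromy.}
Pull back along $u$ the local system of a faithful representation $V_b$ of $P$.
Its Hodge filtration is $\exp(Z')$ applied to the filtration at $b$. The
difference $Z'-\tilde Z'$ lies in $\fn_\dR\otimes\Fil^1\mO\bB_\dR$, so its
exponential preserves $\Fil^0$. Hence the right side of \eqref{eq:lattice} is
$\exp(\tilde Z')(V_b\otimes\Bp)$. By Proposition \ref{shimizu}, the matrix of
this local system is the normalized period matrix for $Z'$, which is
$\tau\Psi\tau^{-1}$.

So $u$ has monodromy $\tau\varrho\tau^{-1}$. Over $C$ it lifts to the quotient
of $\mX^0$ by $\Gamma_J\cap\tau K(p^n)\tau^{-1}$. This group lies in
$\tau\Gamma(p^n)\tau^{-1}$ because $\tau\in J^p$. Translating by $\tau^{-1}$
gives the required map.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Theorems \ref{crit} and \ref{realize}, it remains to write down period
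matrices whose monodromy is wild in all directions. Assume $d\ge1$, and fix a
basis of $L$, so that endomorphisms of $V$ become matrices.

\subsection{Integral lifts of the tangent directions}

Choose $d$ matrix entries $\chi_1,\dots,\chi_d$ for which the corresponding
Pl\"ucker coordinate of $\fn_C\subset\End(V)_C$ is largest. By Cramer's rule, the
basis of $\fn_C$ dual to them consists of matrices of norm $1$.

By \eqref{eq:twist}, the maps $\theta(t\,\cdot)$ and $\theta$ identify
$\fn_\dR\otimes C$ with $\fn_C$ and $\fu^0_\dR\otimes C$ with $\fu_C^0$,
compatibly with brackets. Call a vector \emph{algebraic} if it comes from
$\fn_\dR\otimes\bar k$ or $\fu^0_\dR\otimes\bar k$. Moving the basis slightly, we
get algebraic vectors $\nu_1,\dots,\nu_d\in\fn_C$ of norm $1$ with
\[
\chi_j(\nu_i)\equiv\delta_{ij}\pmod q .
\]

Let $\fu_L\subset\fu$ be the $\mO_{k_0}$-lattice of integral matrices. Since
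$k_0$ is unramified, $\mO_{k_0}\subset A_{\inf}$, and $\nu_i$ lifts to
$\tilde\nu_i\in\fu_L\otimes A_{\inf}$. This is why the ramification of $T$ will
not enter any estimate. Write $\tilde\nu_i=\nu_i'+ty_i$ with
$\nu_i'\in\fn\otimes B_\dR^+$ and $y_i\in\fu^0\otimes B_\dR^+$. As the lift
varies, $\theta(y_i)$ ranges over an open subset of $\fu_C^0$. We choose it to
be algebraic.

\begin{lemma}\label{coset}
Let $c'\in\bar k$, let $\alpha_i\in\Bp$ lift $c'(z_i-1)$, and put
$\Xi=t^{-1}\sum\alpha_i\tilde\nu_i$. After enlarging $k$, there is
$Z\in\fn_\dR\otimes R$ with $Z(b)=0$ and $\exp\Xi\in\exp(\tilde Z)P'(\Bp)$.
\end{lemma}

\begin{proof}
Write $\Xi=x+y$, with $x=t^{-1}\sum\alpha_i\nu_i'$ and $y=\sum\alpha_iy_i$. Since
$\fn$ is an abelian ideal of the nilpotent algebra $\fu$,
\[
\exp\Xi=\exp(\tilde Z)\exp(y),\qquad
\tilde Z=\sum_{j\ge0}\frac{(\ad y)^j(x)}{(j+1)!}\in\fn_\dR\otimes\Bp .
\]
The reduction $Z$ of $\tilde Z$ is a polynomial in the $z_i-1$, with algebraic
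coefficients and no constant term.
\end{proof}

\subsection{The steps with $n\ge n_p$}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Take $c\in\bar k$ with $|c|=|p|^v$, where $v$ is given in the table. Put
$\delta=|p^nc|\,\omega^{-p}$ and $\eta=\delta^2/|2|$.
\[
\begin{array}{c|c|c|c}
p&v&\delta&\eta\\ \hline
\ge5&4/5&\le|p|^{n-9/20}&\le|p|^{2n-9/10}\\
3&2/3&|p|^{n-5/6}&|p|^{2n-5/3}\\
2&5/4&|p|^{n-3/4}&|p|^{2n-5/2}
\end{array}
\]
In each case $c$ satisfies the hypotheses of Lemma \ref{kummer}. The second
hypothesis reads $\frac45(1-\frac1p)<1-\frac1{p-1}$, $\frac49<\frac12$ and
$\frac{15}{16}<1$ respectively. For $n\ge n_p$ we have
\begin{equation}\label{eq:num}
\eta\le\delta<|p^{n-1}|,\qquad \eta<|qp^{n-1}|,\qquad
\delta^j/|j!|\le\eta\quad(j\ge2).
\end{equation}

Apply Lemma \ref{coset} with $c'=p^nc$ and lifts $\alpha_i\in\mR^+$ of norm at
most $|c'|$. Then $\|\Xi\|\le\delta$. For each entry $w_{ab}$ of the matrix
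$w=c\sum(z_i-1)\nu_i$, choose $x_{ab}\in A^\flat$ with
$x_{ab}^\sharp=\exp w_{ab}$. Let $e$ be the matrix with entries
$p^n\log[x_{ab}]/t\in\Be$. By Lemma \ref{add}(1), $\|e\|\le\delta$. Since
$\theta(te)=\theta(t\Xi)$, the matrix $\Xi-e$ has entries in $\mR^+$. Also
$\|\exp\Xi-1-\Xi\|\le\eta$. Lemma \ref{factor}, applied to $\exp\Xi$, gives a
period matrix $\Psi$ for $Z$ with $\|\Psi-1-e\|\le\eta$.

We have $\sigma(e)-e=p^n\kappa(\sigma)$, where $\kappa_{ab}\colon\Pi\to\Z_p$ is
the Kummer character of $\exp w_{ab}$. Hence
$\|\varrho(\sigma)-1-p^n\kappa(\sigma)\|\le\eta$. This matrix has entries in
$\Q_p$, so \eqref{eq:num} forces
\begin{equation}\label{eq:rho}
\varrho(\sigma)\equiv1+p^n\kappa(\sigma)\pmod{qp^n}.
\end{equation}
In the same way $\Psi(b)\equiv1\pmod{p^n}$. Normalizing $\Psi$ conjugates
$\varrho$ by $\Psi(b)$, which preserves \eqref{eq:rho} because $q\mid p^n$.

Theorem \ref{realize} now gives a map $\bT_C\to X(p^n)$, and its Gauss point is a
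$\mK$-point of $X(p^n)$. Consider the homomorphism
\[
\Gamma(p^n)/\Gamma(qp^n)\longrightarrow(\Z/q)^d,\qquad
g\longmapsto\bigl(p^{-n}\chi_j(g-1)\bigr)_j .
\]
By \eqref{eq:rho}, the fiber of the associated torsor over our point is obtained
by extracting $q$-th roots of the elements $\exp\chi_j(w)$. These differ from
$\exp(c(z_j-1))$ by $q$-th powers, since $\chi_j(\nu_i)\equiv\delta_{ij}$. By
Lemma \ref{kummer}, Theorem \ref{crit} applies to this torsor. It applies equally
to $X(qp^n)\to X(p^n)$ and to $X(qp^n)\to X(1)$.
\end{proof}

\subsection{The step $n=0$}

Here the monodromy is not close to $1$, so Lemma \ref{factor} is unavailable. We
obtain the period matrix from a Lang equation instead.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $d\ge1$, we have $m\ge2$ and $p\ge13$. Put
$\Delta=\omega^{-2m/(p-1)}$, so that $1\le\Delta\le\omega^{-1/3}$.

\smallskip\noindent\emph{Step 1: the matrix $g$.}
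Let $\pi=[\epsilon^{1/p}]-1$, $\xi=\varphi(\pi)/\pi$ and $\beta=\pi^{p-3}/\xi$.
The element $\xi$ generates $\ker\theta$. One has
$\|\xi\|_s=\max(|p|^s,|p|)$, and $\|\pi\|_s=\omega^s$ for $s\le p$. Hence
$\|\beta\|_s=\omega^{-2s}$ for $s\le1$. For $s\ge p$ we have
$\|\beta\|_s\le|p|^{p-4}$, and $\|\beta\|_s\to0$ as $s\to\infty$. Put
\[
\Xi=\beta\sum([z_i^\flat]-1)\tilde\nu_i,\qquad g=\exp\Xi .
\]
Lemma \ref{coset} applies with $c'=(\zeta_p-1)^{p-2}$ and gives a period $Z$. As
$\Xi^m=0$ and $m<p$, the entries of $\xi^mg^{\pm1}$ lie in
$\mathrm W(A^{\flat\circ})$. Moreover $\|g^{\pm1}\|_s\le\omega^{-2ms}$ for
$s\le1$.

\smallskip\noindent\emph{Step 2: the Lang equation.}
The matrix $g$ is invertible over $\mathrm W(A^\flat)$, and $A^\flat$ is simply
connected. So there is an invertible matrix $Y=\sum_{i\ge0}p^i[Y_i]$ over
$\mathrm W(A^\flat)$ with $\varphi(Y)=gY$.

Fix $l$ and put $\mu(s)=\max_{i\le l}|p|^i|Y_i|^s$. The equation gives
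$\mu(ps)\le\omega^{-2ms}\mu(s)$ for $s<1$, and $\mu(s)\to1$ as $s\to0$.
Iterating, we find $\mu(s)\le\Delta^s$ for $s<p$, for every $l$. The same
argument applies to $Y^{-1}$. Thus $Y$ is defined and invertible in the range
$s<p$, and
\begin{equation}\label{eq:Y}
\|Y^{\pm1}\|\le\Delta,\qquad
\|Y-[Y_0]\|\le|p|^{1-1/p}\Delta\le\omega^{p-2}\Delta .
\end{equation}
The second estimate follows by letting $s$ tend to $p$. The identity
$Y=\varphi^{-1}(gY)$ extends $Y^{\pm1}$ to all $s$, with poles of order at most
$m$ along the divisors $\varphi^{-j}(\xi)=0$, $j\ge1$.

\smallskip\noindent\emph{Step 3: the period matrix.}
The product $\Phi=\cdots\varphi^2(g)\varphi(g)$ converges on compact ranges of
$s$. It and its inverse have poles of order at most $m$ along
$\varphi^j(\xi)=0$, $j\ge1$. Over $\mR^+$ we have $\Phi\equiv1\bmod t^{p-3}$ and
$\|\Phi-1\|\le|p|^{p-4}$. Since $p-3\ge2m$, the matrix $g^{-1}\Phi g$ has entries
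in $\mR^+$, and it is within $\omega^{-4m}|p|^{p-4}\le|p|$ of $1$.

The matrix $\Psi=\Phi gY$ is fixed by $\varphi$, and $t^m\Psi^{\pm1}$ has no
poles. Also $\Psi=g\Theta$, where $\Theta=(g^{-1}\Phi g)Y$ is invertible over
$\mR^+$. So $\Psi$ is a period matrix for $Z$. We have
$\|\Psi^{\pm1}\|\le\omega^{-2m}\Delta<|p|^{-1/2}$. The matrices
$\varrho(\sigma)$ and $\Psi(b)^{\pm1}$ have entries in $\Q_p$ and norm less than
$|p|^{-1}$, so they lie in $GL(L)$. Theorem \ref{realize} gives a $\mK$-point of
$X(1)$. The residue fields of $X(p)$ over it are copies of the field $\mL$ cut
out by $\varrho\bmod p$.

\smallskip\noindent\emph{Step 4: an equation over $\mL$.}
For $\sigma\in\Pi$ we have
$\|\sigma\Xi-\Xi\|\le\|\beta\|\,\|[\epsilon]-1\|=\omega^{p-2}$. Products of $m$
elements of $\fu$ vanish, so $\|\sigma(g)^{-1}g-1\|\le\omega^{p-2m}$. From
$\sigma\Theta=\sigma(g)^{-1}g\,\Theta\,\varrho(\sigma)$ we get
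\[
\|\sigma\Theta-\Theta\|\le\omega^{p-2m}\Delta
\qquad\text{for }\sigma\in\Gal(\overline\mK/\mL).
\]
By Ax's lemma \cite{Ax}, an element of $\widehat{\overline\mK}$ that this group
moves by at most $r$ lies within $\omega^{-p/(p-1)}r$ of $\mL$. Apply this to
the entries of $\theta(\Theta)$. With \eqref{eq:Y}, we get a matrix $M$ over
$\mL$ such that
\[
|M-Y_0^\sharp|\le\varepsilon:=\omega^{p-2m-3/2},\qquad |M^{\pm1}|\le\Delta .
\]

Put $c_0=(\beta\bmod p)^\sharp$, so that $|c_0|=\omega^{-2}$. Let
$g_0=\exp(c_0\sum(z_i-1)\nu_i)$; then $|g_0^{\pm1}|\le\omega^{-2m}$. Write
$M^{(p)}$ for the entrywise $p$-th power. We have $Y_0^{(p)}=(g\bmod p)Y_0$, and
$\sharp$ is multiplicative, and additive up to a relative error $|p|$. Since
$\Delta^{p-1}=\omega^{-2m}$ and $|p|\Delta\le\varepsilon$, it follows that
\begin{equation}\label{eq:M}
|M^{(p)}-g_0M|\le\omega^{-2m}\varepsilon .
\end{equation}

\smallskip\noindent\emph{Step 5: $\mL$ is wild in all directions.}
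Suppose a unit derivation $\partial=\sum a_i\,\partial/\partial z_i$ satisfies
\eqref{eq:tame}. Then $|\partial M^{(p)}|\le|p|\Delta^p/\omega$, and
\eqref{eq:M} gives $|\partial(g_0M)|\le\omega^{-2m-1}\varepsilon$. The $\nu_i$
commute, so
\[
c_0\sum a_i\nu_i=g_0^{-1}\partial(g_0)
=g_0^{-1}\,\partial(g_0M)\,M^{-1}-\partial(M)\,M^{-1}.
\]
The left side has norm $\omega^{-2}$. The first term on the right has norm at
most $\omega^{-4m-1}\varepsilon\Delta\le\omega^{p-6m-17/6}\le\omega^{-11/6}$. The
second has norm at most $\omega^{-1}\Delta^2\le\omega^{-5/3}$. Both bounds are
smaller than $\omega^{-2}$, a contradiction. Theorem \ref{crit} finishes the
proof.
\end{proof}

\subsection{Arbitrary levels}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Return to the original datum. After conjugating $K_f$, assume $p_f=1$. Choose
$V$, $L$, $K^p$ and $n\ge4$ with $K^pK(p^n)\subset K_f$. The group $Z(P)\cap P'$
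is finite and $K(p^n)$ is torsion-free. So the compact set
$K(p^n)\setminus K(qp^n)$ does not meet $Z(P)(\Q_p)$. Hence there is an open
subgroup $K_p'\subset P(\Q_p)$, normalized by $K_f$, with
\[
K(p^n)\cap Z(P)(\Q_p)K_p'\subset K(qp^n).
\]
Let $K_f'$ consist of the elements of $K_f$ whose $p$-component lies in $K_p'$.
The Galois group of the resulting cover is $\Gamma/\Gamma_Z\Gamma'$, with
$\Gamma_Z$ central in $P$ \cite[Theorem 1.1(1)]{Chen}. We have
$\Gamma(p^n)\cap\Gamma_Z\Gamma'\subset\Gamma(qp^n)$. So each component of the
pullback of this cover to $X(p^n)$ dominates $X(qp^n)$. Now apply Theorem
\ref{crit} at the image of the $\mK$-point constructed for part (1).
\end{proof}

\section{Examples of lower bounds}\label{sec:ex}

Throughout, the level away from $p$ is any neat one.

\subsection{Quaternionic Shimura varieties}

Let $\mathsf D$ be a quaternion division algebra over a totally real field $F$,
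split at $d\ge1$ real places, and let $\mO\subset\mathsf D$ be any $\Z$-order.
Take $P'=\mathrm{Res}_{F/\Q}SL_1(\mathsf D)$ and $L=\mO\otimes\Z_p$. Then $m=2$,
whatever the degree of $F$. So $X(p)\to X(1)$ is $p$-incompressible for every
$p\ge13$. This includes the primes that ramify in $F$ or in $\mathsf D$, and
those at which $\mO$ is not maximal. These varieties are compact, so
$\dim U_1=0$.

\subsection{Kuga varieties over a compact base}

Let $F=\Q$, and let $P'=\mathsf D\rtimes SL_1(\mathsf D)$ act on
$\mathsf D\oplus\Q$ by affine maps, with the lattice $\mO\oplus\Z$. Then $X(1)$ is
the threefold from the introduction, and $m=3$. Hence
$\ed(X(p^2)\to X(1);p)=3$ for $p\ge5$, and $\ed(X(p)\to X(1);p)=3$ for $p\ge19$.

\subsection{Covers of small degree}

For odd $p$, the homomorphism in Theorem \ref{main}(1) is onto, because a
$(\Z/p)^r$-torsor has essential dimension at most $r$. So for $n\ge n_p$, every
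$X(p^n)$ has a connected $p$-incompressible congruence cover with group
$(\Z/p)^d$. No smaller abelian $p$-group can occur. For a compact quotient of the
exceptional domain of type $E_6$ or $E_7$, these covers have degree $p^{16}$ or
$p^{27}$.

\section{Examples of compressible covers}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Embed $P'_{\Q_p}$ in some $GL_r$. Let $x_{ij}$ be the entries of $g-1$, viewed as
coordinates on the space of $r\times r$ matrices. Let $V$ be the space of
polynomials of degree at most $p$ in the $x_{ij}$, with $P'$ acting by right
translation. Let $L_0\subset V$ be the lattice of integral polynomials, and put
\[
L=L_0+\sum_{i,j}\Z_p\cdot x_{ij}^p/p .
\]
Suppose $g\in P'(\Q_p)$ preserves $L$. The constant term of the translate of
$x_{ij}^p/p$ is $(g-1)_{ij}^p/p$, and it must be integral. So $g\equiv1\bmod p$
in $GL_r(\Z_p)$. Then $g$ sends $x_{ij}$ to $x_{ij}+p\ell_{ij}$, with $\ell_{ij}$
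integral of degree at most $1$. The binomial theorem gives
$(g-1)L\subset pL_0$. Hence $K(1)=K(p)$ and $X(p)=X(1)$.
\end{proof}

\begin{remark}
Take $P=\mathbb G_a\rtimes\mathbb G_m$, so that $P'=\mathbb G_a$ and $d=1$. The
same argument applies to polynomials of degree at most $p$ in one variable, with
$\mathbb G_a$ acting by translation. Here $m=\dim V=p+1$, and the cover of level
$p$ is trivial. So a hypothesis on $p$ of the order of $m$ cannot be avoided in
Theorem \ref{main}(2).
\end{remark}

\end{document}
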